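\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Tubular neighbourhoods of nodal sets]{Tubular neighbourhoods of nodal sets in the smooth setting: a logarithmic loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi_\lambda$ be a Laplace eigenfunction on a smooth closed manifold of dimension $n\ge3$. We study the volume of the $\delta$-neighbourhood of its nodal set for $\delta\le\lambda^{-1/2}$. For analytic metrics this volume is comparable to $\delta\sqrt\lambda$.

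First, we show that for smooth metrics it is at least $c\,\delta\sqrt\lambda\,(\log\lambda)^{-\alpha}$, where $\alpha=1$ if $n=3$ and $\alpha<n-2$ if $n\ge4$. There is no loss once $\delta$ is smaller than the wavelength by a fixed power of $\log\lambda$.

Second, we show that a logarithmic loss occurs for a smooth metric on $S^n$, and that $\alpha=1$ is optimal in dimension three. The same metric has eigenfunctions which are positive outside a set of volume $\lambda^{-c}$, and eigenfunctions with nodal measure at least of order $\lambda^{1/2+c}$.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected manifold of dimension $n$ with a smooth metric. Let $\varphi=\varphi_\lambda$ be a real eigenfunction, $-\Delta\varphi=\lambda\varphi$, with nodal set $N_\varphi=\{\varphi=0\}$. The eigenvalue is always assumed large, and $k:=\sqrt\lambda$.

Volume is denoted by $|\cdot|$. Positive constants $c,C$ are independent of $\lambda$ and may change between occurrences. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$.

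\subsection{Tubular neighbourhoods}
Put $T_{\varphi,\delta}=\{x:\dist(x,N_\varphi)<\delta\}$. Its volume is a coarse version of the nodal measure, for which Yau conjectured $\mathcal H^{n-1}(N_\varphi)\sim\sqrt\lambda$. Donnelly and Fefferman \cite{DF} proved this for analytic metrics. For smooth metrics, Logunov proved the lower bound \cite{L1} and a polynomial upper bound \cite{L2}. According to three recent preprints, the conjectured upper bound holds on surfaces \cite{O1}, fails in dimensions three and four \cite{O2}, and fails by a power of $\lambda$ in dimensions five and higher \cite{O3}.

For tubes, the known results are due to Jakobson and Mangoubi and to Georgiev and Mukherjee.

\begin{theorem}[\cite{JM}, \cite{GM}]\label{known}
Let $\delta\le c\lambda^{-1/2}$. If $g$ is analytic, then $|T_{\varphi,\delta}|\sim\delta\sqrt\lambda$. If $g$ is smooth, then for every $\varepsilon>0$
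\begin{equation}\label{GM}
c_\varepsilon\lambda^{1/2-\varepsilon}\delta\le|T_{\varphi,\delta}|\lesssim\delta\,\mathcal H^{n-1}(N_\varphi)\lesssim\lambda^{C}\delta .
\end{equation}
\end{theorem}

The bound $|T_{\varphi,\delta}|\gtrsim\delta\sqrt\lambda$ also holds on smooth surfaces \cite{JM}, and it is natural to expect it on all smooth manifolds. Our first result proves it outside a polylogarithmic range of radii, and with a logarithmic loss inside that range.

\begin{theorem}\label{A}
Let $n\ge3$. There is $\gamma=\gamma(n)\in(0,1)$ such that, whenever $\epsilon:=\delta\sqrt\lambda\le1$,
\begin{equation}\label{main}
|T_{\varphi,\delta}|\gtrsim\delta\sqrt\lambda\,\max\Big\{\epsilon,\ \min\big\{1,\ \epsilon^{-\gamma}(\log\lambda)^{2-n-\gamma}\big\}\Big\}.
\end{equation}
In particular, $|T_{\varphi,\delta}|\gtrsim\delta\sqrt\lambda$ if $\epsilon\le(\log\lambda)^{-(n-2+\gamma)/\gamma}$, and for all $\epsilon\le1$
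\[
|T_{\varphi,\delta}|\gtrsim\frac{\delta\sqrt\lambda}{(\log\lambda)^{\alpha}},\qquad\alpha=\frac{n-2+\gamma}{1+\gamma}.
\]
\end{theorem}

Our second result shows that the expected bound is false in every dimension $n\ge3$.

\begin{theorem}\label{B}
Let $n\ge3$. Every $C^\infty$ neighbourhood of the round metric on $S^n$ contains a smooth metric with a sequence of eigenfunctions, $\lambda\to\infty$, such that for $\delta=\lambda^{-1/2}(\log\lambda)^{-(n-1)/2}$
\[
|T_{\varphi,\delta}|\le\delta\sqrt\lambda\;\frac{(\log\log\lambda)^{n+1}}{(\log\lambda)^{(n-1)/2}} .
\]
\end{theorem}

At this radius, \eqref{main} is therefore attained up to a power of $\log\log\lambda$. For $n=3$ we have $\alpha=1=(n-1)/2$, so the worst possible loss is exactly $(\log\lambda)^{1+o(1)}$. For $n\ge4$ the optimal power of the logarithm lies in $[\frac{n-1}2,n-2)$, and we do not determine it.

\subsection{Two further remarks on nodal geometry}
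For analytic metrics, the sets $\{\varphi>0\}$ and $\{\varphi<0\}$ have comparable volumes \cite{DF}. The quasi-symmetry conjecture asks for the same in the smooth case. Logunov and Nazarov proved it on surfaces; see the account in \cite{MW}. Locally, the asymmetry of sign is at most logarithmic in the doubling index on surfaces \cite{NPS} and for Euclidean harmonic functions \cite{W}. For smooth metrics in higher dimensions the situation is different.

\begin{theorem}\label{C}
There is $c=c(n)>0$ such that the metric in Theorem \ref{B} can be chosen to have two more sequences of eigenfunctions, satisfying respectively
\begin{enumerate}
\item[(a)] $|\{\varphi\le0\}|\le\lambda^{-c}$;
\item[(b)] $|T_{\varphi,\delta}|\ge|S^n|/2$ for $\delta=\lambda^{-1/2-c}$.
\end{enumerate}
\end{theorem}

Part (a) disproves quasi-symmetry for $n\ge3$, even with an allowed loss of $\lambda^\varepsilon$. Part (b) shows that the upper bound in \eqref{GM} cannot be improved to $\lambda^{1/2+\varepsilon}\delta$. By \eqref{GM} it also gives $\mathcal H^{n-1}(N_\varphi)\gtrsim\lambda^{1/2+c}$, which extends the power law of \cite{O3} to dimensions three and four.

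\subsection{Sources of the methods}
The proof of Theorem \ref{A} uses the tunnels and the extremal argument of \cite{L1}, which were adapted to tubes in \cite{GM}. Summation over layers of stable growth appears in \cite{LPS,W}.

The framework for the examples is that of \cite{O2,O3}: a logarithmic envelope obeying a Hessian condition is steepened by two-stage corrugations, realized by random beams, and made exact by a change of metric. We reprove the version that we need. Doubly exponential growth in thin tubes is the mechanism of the local examples in \cite{NPS,W}. The new ingredients are a corrugation that gains a power of $\lambda$ on nearly all of the manifold, the flat regions of the envelope, and the hierarchy of tubes inside them.

\section{Auxiliary results on growth and doubling}\label{aux}
In this section and the next, all radii are $O(r_0/k)$, with $r_0=r_0(M,g)$ small. The function $U(x,t)=e^{kt}\varphi(x)$ is harmonic on $M\times\RR$, and $e^{kt}\sim1$ at this scale. Hence Harnack's inequality and gradient estimates apply to $\varphi$. Put
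\[
h_x(r)=\log\sup_{B(x,r)}|\varphi|,\qquad m_x(r)=\frac12\log\Big(r^{-n}\int_{\partial B((x,0),r)}U^2\Big).
\]
Let $\beta_x(r)$ be $e^{Cr}$ times the frequency of $U$ at $(x,0)$. By \cite{GL} it is nondecreasing, and by \cite{DF} we have $\beta_x(r)\lesssim k$. The usual formula for $m_x'$ and elliptic estimates give, for $0<t\le r$,
\begin{equation}\label{freq}
\begin{gathered}
\tfrac12\beta_x(r)-1\le r\,m_x'(r)\le2\beta_x(r)+1,\\
m_x(r)-C\le h_x(r)\le m_x(r+t)+C\log(2r/t).
\end{gathered}
\end{equation}
In particular $\beta_x(r)\lesssim1+h_x(4r)-h_x(r)$.

Fix finitely many small normal coordinate charts covering $M$. For a cube $Q$ in one of them, let $\widehat Q=Q\times I$ be a cube in $M\times\RR$, and set
\[
\cN(Q)=\sup_{p\in\widehat Q,\ \rho\le\operatorname{diam}\widehat Q}\log\frac{\sup_{B(p,10(n+1)\rho)}|U|}{\sup_{B(p,\rho)}|U|}.
\]
This does not depend on the position of $I$, and it is monotone under inclusion. By \eqref{freq} and the definition, for every subcube $q\subset Q$ of comparable size,
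\begin{equation}\label{cube}
\cN(Q)\lesssim1+\log\frac{\sup_{CQ}|\varphi|}{\sup_Q|\varphi|},\qquad\log\frac{\sup_{3Q}|\varphi|}{\sup_q|\varphi|}\lesssim1+\cN(Q).
\end{equation}

We apply \cite[Theorem 5.3]{L1} to $U$. Exceptional subcubes of $\widehat Q$ come in whole columns, so it reads as follows.

\begin{theorem}[Logunov]
There are $\gamma_0(n)>0$ and $N_0(M,g)$ such that the following holds for every integer $B_0\ge C(n)$. If $Q$ is cut into $B_0^n$ equal subcubes, then at most $B_0^{n-1-\gamma_0}$ of them have $\cN>\max(\cN(Q)/2,N_0)$.
\end{theorem}

\begin{lemma}\label{bad}
There are an integer $B_0\ge3$ and $\gamma\in(0,1)$, depending only on $n$, with the following property. If $B=B_0^j$ and $Q$ is cut into $B^n$ equal subcubes, then at most $B^{n-1-\gamma}$ of them have $\cN>\max(B^{-\gamma}\cN(Q),N_0)$.
\end{lemma}

\begin{proof}
Each subcube ends a chain of $j$ subdivisions. Call a step good if the new index is at most the larger of $N_0$ and half the old index. Put $a=\gamma_0/(4n)$ and take $B_0^{\gamma_0/4}\ge2$. At most $2^jB_0^{naj}B_0^{(n-1-\gamma_0)j}\le B^{n-1-\gamma_0/2}$ chains have fewer than $aj$ good steps. All other chains end with index at most $\max(2^{-aj}\cN(Q),N_0)$.
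\end{proof}

\section{Lower bounds for the tube: Theorem \ref{A}}
\subsection{Idea of proof}
In a wavelength ball the frequency is at most $Ck$. It is therefore essentially constant across most spherical layers of relative width $1/\log\lambda$. If it is large in such a layer, the layer contains more separated zeros than a hypersurface would, by a power of the number of subdivisions. This power absorbs all logarithmic losses at smaller scales. We then add the contributions of about $\log\lambda$ layers.

\begin{lemma}\label{layer}
There are $C_0,c_0>0$ with the following property. Suppose that $R\le r_0/k$, $R/2\le r-w<r+w\le R$, and
\[
\beta_x(r+w)\le10\beta_x(r-w),\qquad K:=\beta_x(r-w)\,w/R\ge C_0\log(R/w).
\]
Then for $1\le B\le K^{1/2}$ the layer $\mathcal A=B(x,r+w)\setminus B(x,r-w)$ contains $\gtrsim B^{n-1+\gamma}$ disjoint balls $B(z,c_0w/B)$ with $\varphi(z)=0$ and $\beta_z(c_0w/B)\lesssim K$.
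\end{lemma}

\begin{proof}
We choose constants $a$, $\theta$, $B_1$, $C_0$ in this order. After adjusting $c_0$, we may assume that $B\ge B_1$ is a power of $B_0$. Write $h=h_x$. By \eqref{freq}, for $\theta w\le t\le w/2$,
\begin{equation}\label{growth}
h(r+t)-h(r)\lesssim Kt/w,\qquad h(r)-h(r-t)\gtrsim Kt/w .
\end{equation}
The constants here are independent of $\theta$, because a large $C_0$ absorbs the logarithmic terms.

Choose $y\in\overline B(x,r)$ with $|\varphi(y)|=e^{h(r)}$. Then $\dist(x,y)\ge r-w/10$. Let $y'$ lie on the geodesic from $y$ to $x$, at distance $aw$ from $y$. Let $Q$ be a cube centred at $y$ with $y'$ at the centre of a face. For small $a$, a large fixed dilate of $Q$ lies in $B(y,w/4)\subset\mathcal A$. Let $Q_1\ni y$ be a $B_0$-adic subcube of $Q$ with side between $\theta w$ and $B_0\theta w$. By \eqref{cube} and \eqref{growth}, $\cN(Q)\lesssim K$ and $\cN(Q_1)\lesssim\theta K$.

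Cut $Q$ into $B^n$ cubes $q$, arranged in rows parallel to $yy'$, and put $\Phi(q)=\log\sup_q|\varphi|$. Apply Lemma \ref{bad} to $Q_1$ at every scale. Since $\sum_{i\ge1}B_0^{-i}\le1/2$, at least half of the cubes $q\subset Q_1$ lie in no exceptional cube. Summing \eqref{cube} along the chain from $Q_1$ to such a cube gives
\[
\Phi(q)\ge h(r)-C\theta K-C\log B .
\]
On the other hand, every row through $Q_1$ ends within $C\theta w$ of $y'$, in a cube with $\Phi\le h(r-aw/2)\le h(r)-caK$. Fix $\theta$ small. Then $\Phi$ varies by $\gtrsim K$ along each of $\gtrsim B^{n-1}$ rows.

At most $B^{n-1-\gamma}$ rows contain a cube with $\cN(q)>CKB^{-\gamma}$. We discard them, which leaves $\gtrsim B^{n-1}$ rows if $B_1$ is large. Along a remaining row, $\Phi$ changes by $O(KB^{-\gamma})$ from $q$ to the next cube. By Harnack's inequality it changes by $O(1)$ if $5q$ contains no zero. As $B\le K^{1/2}$, each of these rows has $\gtrsim B^\gamma$ cubes with a zero in $5q$. A fixed proportion of these zeros are $cw/B$-separated.

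For each such zero $z$ and $\rho=\operatorname{diam}3Q$ we have $y\in B(z,\rho)$ and $B(z,4\rho)\subset B(y,w/4)$. Hence $\beta_z(\rho)\lesssim K$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Write $T=T_{\varphi,\delta}$. The function $f=\min(1,\dist(\cdot,N_\varphi)/\delta)$ vanishes on the boundary of each nodal domain, and each nodal domain has first Dirichlet eigenvalue $\lambda$. Thus
\[
\lambda(|M|-|T|)\le\lambda\int f^2\le\int|\nabla f|^2\le|T|/\delta^2,
\]
so $|T|\gtrsim\epsilon^2$. With $L=\log\lambda$, this proves \eqref{main} when $\epsilon\ge c/L$.

For a zero $x$ and $\delta\le R\le r_0/k$, set
\[
F(x,R)=\frac{|T\cap B(x,R)|}{\delta R^{n-1}},\qquad G(N)=\inf\{F(x,R):\beta_x(R)\le N\}.
\]
Trivially $F\gtrsim(\delta/R)^{n-1}$, so $G$ is positive. It is also nonincreasing. For a layer as in Lemma \ref{layer} with $\delta\le c_0w$, the choice $B=\min(c_0w/\delta,K^{1/2})$ gives
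\begin{equation}\label{onelayer}
|T\cap\mathcal A|\gtrsim\delta w^{n-1}\min\big\{(w/\delta)^\gamma,\ K^{\gamma/2}G(CK)\big\}.
\end{equation}
Indeed, in the first case the balls have radius $\delta$ and lie in $T$.

Fix a large constant $N_1$. Let $N\ge N_1$ and $\beta_x(R)\le N$.

\medskip\noindent\textbf{Case I: $\beta_x(R/2)\le N_1$.}
By \eqref{freq}, Harnack's inequality and $\varphi(x)=0$,
\[
\sup_{B(x,R/8)}(\pm\varphi)\gtrsim\sup_{B(x,R/16)}|\varphi|\gtrsim\sup_{B(x,R/4)}|\varphi|.
\]
So $B(x,R/4)$ contains two balls of radius $cR$ on which $\varphi$ has opposite signs. Every coordinate line parallel to the line of their centres and meeting both balls contains a zero between them. It therefore meets $T\cap B(x,R)$ in length $\gtrsim\delta$. Hence $F(x,R)\gtrsim1$.

\medskip\noindent\textbf{Case II: $\beta_x(R/2)>N_1$.}
Put $r_1=R/2$ and $r_{i+1}=r_i+2R/\log^2\beta_x(r_i)$. Stop at the first $i$ with $\beta_x(r_{i+1})\le10\beta_x(r_i)$. Until then $\beta_x(r_i)\ge10^{i-1}N_1$, so the process stops before reaching $R$. With $b=\beta_x(r_i)\in[N_1,N]$, we obtain a layer with $w=R/\log^2b$ and $K=b/\log^2b$. Use \eqref{onelayer} if $\delta\le c_0w$, and the trivial bound otherwise. For $N_1$ large this gives
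\begin{equation}\label{rec}
F(x,R)\ge\min\big\{c(R/\delta)^\gamma(\log N)^{-2n},\ b^{\gamma/3}G(b)\big\}.
\end{equation}

Now $b^{\gamma/3}G(b)\ge2G(N)$. Taking the infimum over both cases, we get $G(N)\gtrsim(\log N)^{-2n}$. Inserting this into \eqref{rec} gives
\begin{equation}\label{crude}
F(x,R)\gtrsim\min\{1,(R/\delta)^\gamma(\log N)^{-2n}\}\qquad\text{whenever }\beta_x(R)\le N .
\end{equation}

Finally, let $R=r_0/k$, $\epsilon\le c/L$ and $A=6n/\gamma$. If $\beta_x(R/2)\le L^A$, then \eqref{crude} for the ball $B(x,R/2)$ gives $F(x,R)\gtrsim1$. Otherwise cut $[R/2,R]$ into $\lceil2L\rceil$ equal intervals. Since $\beta_x(R)\le\lambda$, the frequency grows tenfold on at most $L$ of them. The others give at least $L$ disjoint layers with $w\sim R/L$ and $K\gtrsim L^{A-1}$. In each of them $K^{\gamma/2}G(CK)\gtrsim K^{\gamma/3}\gtrsim L^n$. Adding up \eqref{onelayer}, we find
\[
F(x,R)\gtrsim\min\{1,L^{2-n}(\epsilon L)^{-\gamma}\}.
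\]
The nodal set is $C/k$-dense, so there are $\gtrsim k^n$ disjoint balls of radius $R$ centred on it. Summing over them proves \eqref{main}. \qed

\section{The examples: Theorems \ref{B} and \ref{C}}
\subsection{Idea of proof}
We prescribe the approximate size $e^\psi$ of the eigenfunction. At each point, either $\psi$ must satisfy a convexity condition, or $e^\psi$ must be the size of a known exact solution.

We corrugate $\psi$ until its slope exceeds $k^{1+c}$ on nearly all of the sphere. We then dig wells whose flat bottoms, called plateaus, cover nearly all of the sphere. On a plateau the eigenfunction is a positive solution. For such a solution to exist, a plateau much larger than the wavelength must be pierced by a set of sufficient capacity. We use thin tubes. The eigenfunction grows doubly exponentially along them, which limits their aspect ratio to about $\log\lambda$.

\subsection{Preliminaries}\label{prelim}
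Let $M=S^n\subset\mathbb C\times\RR^{n-1}$, with round metric $g_0$ and complex coordinate $z$. Put $\vartheta=\arccos|z|$, the round distance to the circle $\Gamma=\{|z|=1\}$. Let $\cG$ consist of the smooth metrics $g$ such that $\|g-g_0\|_{C^2}<\varepsilon_0$ and $g-g_0$ vanishes to infinite order on $\Gamma$. Here $\varepsilon_0(n)$ is small. This is a Baire space in the $C^\infty$ topology, and metrics equal to $g_0$ near $\Gamma$ are dense in it.

Fix one of the latter metrics $g$, and let $\lambda=k^2=N(N+n-1)$ with $N\to\infty$. From now on $c$ and $C$ depend only on $n$, while the threshold for $N$ may depend on $g$. Implied constants in estimates of arbitrary order may depend on $g$ and on the order. The round eigenfunction $Y=\re z^N$ satisfies
\begin{equation}\label{Y}
|\nabla Y|_{g_0}^2=N^2(|z|^{2N-2}-Y^2).
\end{equation}

Where $\nabla\psi\ne0$, put $\nu=\nabla\psi/|\nabla\psi|$, $\kappa=|\nabla\psi|^2/(|\nabla\psi|^2+k^2)$ and
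\[
\cM\psi=\max_{t\perp\nu,\ |t|=1}\frac{\kappa\,\nabla^2\psi(\nu,\nu)+\nabla^2\psi(t,t)}{|\nabla\psi|}.
\]
Small constants $0<\eta_1\ll\eta$, depending on $n$, will be fixed in Subsection \ref{iteration}. Let $\mu_*=k^{-\eta/20}$, and let $\sigma$ be a parameter with
\[
k^{-\eta_1}\le\sigma\le(\log k)^{-1/\eta_1}.
\]

\begin{definition}
A function $\psi$ is \emph{admissible} at $x$ if there are $\rho\le1$ and a $C^3$ function $\psi_*\le\psi$ on $B(x,\rho)$, with $\psi_*(x)=\psi(x)$, such that $p=\nabla\psi_*(x)$ satisfies
\[
\sup|\nabla^j\psi_*|\le|p|\rho^{1-j}\ (j=2,3),\quad\cM\psi_*(x)\ge\frac{\mu_*}\rho,\quad|p|\ge\mu_*k,\quad|p|\rho\ge k^\eta .
\]
\end{definition}

The following proposition is proved in the Appendix.

\begin{proposition}\label{realize}
Let $\psi$ be $k^C$-Lipschitz and $\omega=e^\psi$. Let $v_0$ be smooth and equal to $Y$ on $\{\vartheta\le\sigma\}$, with
\[
|\nabla^jv_0|\lesssim_jk^{C(j+1)}\omega,\qquad|\nabla^j(\Delta+\lambda)v_0|\lesssim_{j,m}k^{-m}\omega\qquad\text{for all }j,m .
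\]
Suppose that at every point where $|v_0|+|\nabla v_0|<\omega$, we have $\vartheta\ge3\sigma/2$ and $\psi$ is admissible. Then, given a neighbourhood of $g$ in $\cG$, for all large $N$ it contains a metric for which $\lambda$ is a simple eigenvalue. The eigenfunction can be normalized so that
\[
k^{-C}\omega\le|\varphi|+|\nabla\varphi|\le k^C\omega,\qquad\varphi>0\ \text{ on }\{v_0\ge\omega\}.
\]
\end{proposition}

Our initial envelope is
\[
\psi_{\rm in}=\max(N\log|z|,\psi_0),\qquad\psi_0=\tfrac k2(|z|-1)-k\sigma^2 .
\]
The first term is the larger for $\vartheta\le3\sigma/2$. The second exceeds it by at least $k\sigma^2$ for $\vartheta\ge3\sigma$.

Given a point $x\notin\Gamma$, rotate $z=a+ib$ so that $b(x)=0$ and $a(x)\ge0$. Since $|z|\ge a+b^2/2$, the function $\psi_*=\frac k2(a+b^2/2-1)-k\sigma^2$ touches $\psi_0$ from below at $x$. For the round metric we have, at $x$,
\[
|\nabla\psi_*|=\tfrac k2\sin\vartheta,\qquad\kappa\le\tfrac14\sin^2\vartheta,\qquad\nabla^2\psi_*=\tfrac k2(db^2-a\,g_0).
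\]
The choice $t=\nabla b$ gives $\cM\psi_*(x)\ge(1-\cos\vartheta)/(2\sin\vartheta)\ge\vartheta/4$. Passing to $g$ changes this by $O(\varepsilon_0\vartheta)$, because $\nabla^j(g-g_0)=O(\varepsilon_0\vartheta^{2-j})$ for $j=0,1$. Thus
\begin{equation}\label{initial}
\cM\psi_*(x)\ge\vartheta/5,\qquad\text{and hence }\cM\psi_0\ge\vartheta/5\text{ for }0<\vartheta<\pi/2 .
\end{equation}

\subsection{Corrugations and wells}
Project the faces of a cube radially onto $S^n$, and use dyadic cubes in these charts. Let $\bar\mu$ be a small constant. A \emph{cell} of $\psi$ is a dyadic cube $Q$ of side $\ell=\ell(Q)$, together with a \emph{margin} $\mu\in(0,\bar\mu]$, such that on $Q$
\[
\psi\in C^3,\qquad\nabla\psi\ne0,\qquad|\nabla^j\psi|\le|\nabla\psi|\ell^{1-j}\ (j=2,3),\qquad\cM\psi\ge\mu/\ell .
\]
On a cell, $|\nabla\psi|\sim S(Q):=\inf_Q|\nabla\psi|$.

\begin{lemma}[Corrugation]\label{corr}
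Let $(Q,\mu)$ be a cell. There is a $C^3$ function $\tilde\psi$ on $Q$, equal to $\psi$ within distance $\mu^5\ell$ of $\partial Q$, and a partition of almost all of $Q$ into cells $(Q',\mu')$ of $\tilde\psi$, called children, such that:
\begin{enumerate}
\item[(a)] $|\nabla\tilde\psi|\sim|\nabla\psi|$ and $\int_Q|\nabla\tilde\psi|^{-1}\le(1-c)\int_Q|\nabla\psi|^{-1}$;
\item[(b)] $|\nabla^j\tilde\psi|\lesssim|\nabla\tilde\psi|(\mu^{10}\ell)^{1-j}$ for $j=2,3$, and $\cM\tilde\psi\gtrsim\mu/\ell$;
\item[(c)] $\mu^{10}\mu'\ell\le\ell(Q')\le\min(\ell/2,\dist(Q',\partial Q))$;
\item[(d)] for $t\le\bar\mu$, the children with $\mu'<t$ have total volume $\lesssim t^{1/24}|Q|$.
\end{enumerate}
The constants do not depend on $\bar\mu$, provided that it is small.
\end{lemma}

\begin{proof}
Rescale so that $\ell=1$. Cut $Q$ into dyadic cubes $q$ of side $\sim\mu^3$. In each $q$, divide $\psi$ and $k$ by the slope at the centre. Choose affine coordinates which are orthonormal at the centre, with $\nabla\psi=e_1$ there and with $e_2$ attaining the maximum in $\cM\psi$. The Hessian $\mathsf H$ at the centre and the value $\kappa_0$ of $\kappa$ there satisfy
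\[
|\mathsf H|\le1,\qquad\kappa_0\mathsf H_{11}+\mathsf H_{22}\ge\mu,\qquad\mathsf H_{23}=0 .
\]
On $q$, the tensors $g$, $d\psi$, $\nabla^2\psi$ are constant up to $O(\mu^3)$, and the Christoffel symbols are bounded. Also, $\kappa$ is a Lipschitz function of the logarithm of the slope, uniformly in $k$.

Let $f$ be smooth and $2$-periodic, with $f''=3$ on $[-1+\mu,1-\mu]$, $|f|+|f'|\lesssim1$, and $|f^{(j)}|\lesssim\mu^{1-j}$ for $j=2,3$. Extend
\[
\Pi(y_2,y_3)=(1-y_2^2)\big((1-\mu)^2-y_3^2\big)_+
\]
periodically from $[-1,1]^2$. Take cutoffs $0\le\chi_1,\chi_2\le1$ in $q$, with $\chi_1=1$ on the support of $\chi_2$. They equal $1$ at distance more than $\mu^4$ from $\partial q$, vanish at distance less than $c\mu^4$, and have $j$-th derivatives $O(\mu^{-4j})$. With $r=\mu^{10}$ and a small constant $a$, put
\[
\Lambda=\chi_2\,\Pi(x_2/r,x_3/r),\qquad\tilde\psi=\psi+r^2\chi_1f(x_3/r)-ar\Lambda^4 .
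\]
This function is $C^3$, and its $j$-th derivatives are $O(r^{1-j})$ for $j=2,3$. Moreover
\[
d\tilde\psi=dx_1-4a\Lambda^3\chi_2(\Pi_2\,dx_2+\Pi_3\,dx_3)+O(\mu^3),
\]
where $\Pi_2,\Pi_3$ are the partial derivatives of $\Pi$. So the slope is at least $1-C\mu^3$ everywhere, and at least $1+c$ on a fixed proportion of $q$. This proves (a). We claim that
\begin{equation}\label{margin}
\cM\tilde\psi\gtrsim\mu+\Lambda^4/r .
\end{equation}

The term containing $f$ has Hessian $\chi_1f''dx_3^2+O(\mu^6)$. Where $\Lambda=0$, we have $\nu=e_1+O(\mu^3)$ and we take $t=e_2+O(\mu^3)$. That term then contributes $O(\mu^5)$, and \eqref{margin} follows.

Where $\Lambda>0$, choose a unit vector $t'$ in the $(e_2,e_3)$-plane with $d\Pi(t')=0$. Then $d\tilde\psi(t')=O(\mu^3)$. So we can take for $t$ the normalization of a vector $t'+O(\mu^3)e_1$. Here $\chi_1f''=3$, and $\kappa_0\mathsf H_{11}+(\mathsf H+3dx_3^2)(t',t')\ge\mu$ for every such $t'$. Therefore the first two terms of $\tilde\psi$ contribute at least $\mu-C\mu^3-C\Lambda^3$ to the numerator of $\cM\tilde\psi$.

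The last term of $\tilde\psi$ has Hessian
\[
\mathsf H'=-4ar(\Lambda^3\nabla^2\Lambda+3\Lambda^2d\Lambda^2).
\]
Since $(-\log\Pi)''\ge2I$, we have $\Pi''(t',t')\le-2\Pi$. Derivatives of $\chi_2$ cost $O(r\mu^{-8})=O(\mu^2)$, and Christoffel symbols cost $O(\Lambda^3)$. The second and third components of $\nu$ are $O(\mu^3+a\Lambda^3)$. Thus
\begin{align*}
\mathsf H'(t,t)&\ge7a\Lambda^4/r-C\mu^2-C\Lambda^3,\\
|\mathsf H'(\nu,\nu)|&\lesssim a\Lambda^2(\mu^6+a^2\Lambda^6)/r+\mu^2+\Lambda^3 .
\end{align*}
Fix $a$ so small that $Ca^3\le a$. By Young's inequality, $Ca\Lambda^2\mu^6/r$ and $C\Lambda^3$ are each at most $a\Lambda^4/r+C'\mu^2$. This proves \eqref{margin}, and hence (b).

Define $s(x)=c\min\{r(\Lambda+\mu),\dist(x,\partial Q)\}$, which is a Lipschitz function. The children are the maximal dyadic cubes with $\ell(Q')\le\inf_{Q'}s$. On each of them $s\sim\ell(Q')$. By \eqref{margin},
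\[
\cM\tilde\psi\gtrsim(\Lambda+\mu)^{11}/r\gtrsim(\ell(Q')/r)^{11}/r\quad\text{on }Q'.
\]
So $Q'$ is a cell with margin $\mu'=\min\{\bar\mu,c(\ell(Q')/r)^{12}\}$, and (c) holds. If $\mu'<t$, then $s\lesssim rt^{1/12}$ on $Q'$. The set $\{\Lambda+\mu<u\}$ has volume $\lesssim u^{1/2}|Q|$ for every $u>0$, which gives (d).
\end{proof}

We now fix $\bar\mu$ so small that the children of margin $\bar\mu$ fill at least half of $Q$.

\begin{lemma}[Well]\label{well}
Let $(Q,\bar\mu)$ be a cell with $\ell\le k^{-1/2}$ and $S=S(Q)\ge k\log k$. In affine coordinates which are orthonormal at the centre of $Q$, there are a ball $D$ of radius $\sim\ell$ with $2D\subset\frac12Q$, a hyperplane $H$ through its centre, a number $h$, and a function $\tilde\psi=\max(\psi_+,\psi_-)$ equal to $\psi$ outside $\frac12Q$, such that:
\begin{enumerate}
\item[(a)] $\tilde\psi=\psi_\pm$ on the two closed sides of $H$. Within distance $c\ell$ of its side, $\psi_\pm$ is $C^3$, with $|\nabla\psi_\pm|\sim S$, $|\nabla^j\psi_\pm|\lesssim S\ell^{1-j}$ for $j=2,3$, and $\cM\psi_\pm\gtrsim1/\ell$.
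\item[(b)] The \emph{plateau} $\cP=\{x\in D:\tilde\psi<h\}$ has volume $\gtrsim|Q|$, and $\tilde\psi\ge h+cS\ell$ on $\partial D$. In $2D$, the function $\tilde\psi$ increases at rate $\gtrsim S$ along the normals leaving $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $\ell=1$, the centre is $0$, and $\nabla\psi(0)=e_1$. Up to errors tending to $0$ as $k\to\infty$, the metric is Euclidean and $\kappa=1$. The numerator of $\cM$ is then the largest trace of the Hessian on a two-plane containing the gradient.

Take a small constant $\varepsilon$, put $\varepsilon'=\varepsilon/100$, and let $\chi$ be a fixed cutoff in $\frac12Q$ equal to $1$ near $0$. Set
\[
f(x)=\varepsilon\log(|x|+\varepsilon'),\qquad\psi_\pm=\psi+\chi(x)f(x\pm\varepsilon'e_2),\qquad H=\{x_2=0\}.
\]
The Hessian of $f$ has trace at least $\varepsilon\varepsilon'|x|^{-1}(|x|+\varepsilon')^{-2}$ on every two-plane. For $|x|\le\varepsilon^{3/4}$ this is $\gtrsim\varepsilon^{-1/4}$, and it dominates $\nabla^2\psi$. For $|x|\ge\varepsilon^{3/4}$, the gradient changes by $O(\varepsilon^{1/4})$ and all added traces are at least $-C\varepsilon$. So the margin of $\psi$ survives there.

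Put $y=x/\varepsilon$. As $\varepsilon\to0$, in $C^1$ on $\{|y|\le2,\ \pm y_2\ge0\}$,
\[
\frac{\psi_\pm-\psi(0)}\varepsilon-\log\varepsilon\longrightarrow y_1+\log\Big(\Big|y\pm\frac{e_2}{100}\Big|+\frac1{100}\Big).
\]
The $y_2$-derivative of the limit is nonzero and has the sign $\pm$. For $|y|\ge2$ the added gradient is too small to cancel $\nabla\psi$. Hence the gradient never vanishes, and (a) follows. The limit is less than $-3$ at $0$ and greater than $-1$ on $|y|=1$. Take $D=\{|y|<1\}$, and let $h$ correspond to the value $-2$.
\end{proof}

Let $Z=\partial Q\cup H\cup\overline\cP$. The children of a well are the maximal dyadic cubes in $Q$ with $\ell(Q')\le c\dist(Q',Z)$. They are cells with margin $\mu'=c\,\ell(Q')/\ell$. By (b), the $t\ell$-neighbourhood of $\partial\cP$ has volume $\lesssim t|Q|$. Thus these children also satisfy (c) and (d) of Lemma \ref{corr}, with a different constant in (d).

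\subsection{The iteration}\label{iteration}
By \eqref{initial}, the dyadic cubes of side $\sim\sigma^{1/3}$ contained in $\{C\sigma^{1/3}\le\vartheta\le\pi/2-C\sigma^{1/3}\}$ are cells of $\psi_{\rm in}$. They have margin $\sigma$ and slope $\gtrsim\sigma^{1/3}k$. They cover all but $O(\sigma^{1/3})$ of the volume.

Let $k^{-1-\eta_1}\le\ell_*\le k^{-1+\eta_1}$. With a constant $C_1$ chosen below, call a cell \emph{live} if
\[
\mu\ge\sigma,\qquad\ell(Q)\ge\sigma^{C_1}\ell_*,\qquad S(Q)\ge\sigma k,\qquad S(Q)\ell(Q)\ge k^{4\eta}.
\]
Only live cells are processed.

In the \emph{first phase} we corrugate every live cell of side greater than $\ell_*$, then do the same with its children, and so on. The \emph{second phase} starts from the resulting live cells of side at most $\ell_*$, and has $J=\lceil\log(1/\sigma)\rceil$ rounds. In each round we corrugate every live cell, and then dig a well in every live child of margin $\bar\mu$. Lemma \ref{well} applies, since there $S\ge k^{4\eta}/\ell_*$.

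Sides at least halve at each step. So there are $O(\log k)$ generations and finitely many modifications, and all slopes are at most $k^C$.

\begin{proposition}\label{cover}
For suitable constants $c_1,C_1,\eta,\eta_1$, each of the following families covers all but $O(\sigma^c)$ of the volume:
\begin{enumerate}
\item[(a)] the live cells at the end of the first phase with $S(Q)\ge k^{1+c_1}$;
\item[(b)] the plateaus.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a point at random. Let $(Q_j,\mu_j)$ be the successive cells containing it, and $S_j$ the successive slopes at it. The sequence ends in a plateau or in a cell which is not processed; after that we put $\mu_j=1$.

By (d), the conditional expectation of $\mu_{j+1}^{-1/48}$ given $Q_j$ is bounded. Markov's inequality therefore gives a constant $C_2$ such that, starting from any cell,
\begin{equation}\label{LD}
\mathbb P(\text{the product of the next $j$ margins is less than }e^{-C_2j})\le e^{-j}.
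\end{equation}
By Lemma \ref{corr}(a),
\begin{equation}\label{gain}
\mathbb E\big[S_j^{-1};\ Q_j\text{ arises in the first phase}\big]\lesssim(1-c)^j\sigma^{-1/3}k^{-1}.
\end{equation}
Put $j_0=\lceil\log k/(50C_2)\rceil$. Fix $c_1$ so small that $(1-c)^{j_0}\le k^{-4c_1}$, and let $\eta=c_1/10$. The constant $\eta_1$ is chosen last. We discard the following events.
\begin{enumerate}
\item The point lies in no initial cell, or some $\mu_j<\sigma$. This has probability $\lesssim\sigma^{1/24}\log k$.
\item In the first phase, some $S_j<\sigma^{2/3}k$, or $S_j<k^{1+2c_1}$ for some $j\ge j_0$. By \eqref{gain} this has probability $\lesssim\sigma^{1/3}+k^{-c_1}$.
\item $\ell(Q_j)<k^{-1/2}$ for some $j\le j_0$. By (c) we have $\ell(Q_j)\ge\sigma^{11}(\mu_1\cdots\mu_j)^{11}$, so by \eqref{LD} this has probability at most $e^{-j_0}$.
\end{enumerate}
Outside these events, every cell of the first phase has side at least $\sigma^{11}\ell_*$. It satisfies $S\ell\ge k^{c_1}$, by (2) and (3) if $j\le j_0$, and by (2) if $j\ge j_0$. So it is live. The last such cell has $j>j_0$, which proves (a).

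The second phase has at most $2J$ steps, and each lowers the slope by a bounded factor. By \eqref{LD} and (c), outside a further event of probability at most $\sigma$, all its cells have side at least $\sigma^{C_1}\ell_*$. This fixes $C_1$. Their slopes are at least $\sigma^Ck^{1+c_1}$, so they are live if $\eta_1$ is small. Finally, in each round the sequence ends with conditional probability at least $c$. So it survives all $J$ rounds with probability at most $(1-c)^J\le\sigma^c$. This proves (b).
\end{proof}

\subsection{Proof of Theorems \ref{B} and \ref{C}}
For Theorem \ref{B}, take $\sigma=(\log k)^{-A}$, with $A\ge1/\eta_1$ so large that the plateaus miss only $O((\log k)^{-n})$ of the volume. Take $\ell_*=\sigma^{-C_1}(\log k)^n/k$. Every cell containing a well then has side between $(\log k)^n/k$ and $(\log k)^C/k$.

\medskip\noindent\textbf{Step 1: Thin tubes.}
Fix a well and use the coordinates of Lemma \ref{well}. With $\delta$ as in Theorem \ref{B} and a small constant $c_2$, put
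\[
L=\frac{c_2\log k}{\log\log k},\qquad w_j=4^j\delta,\qquad s_j=Lw_j .
\]
Let $m\lesssim\log\log k$ be the least integer such that $s_m$ is at least the radius of $D$. Translate so that $D$ is centred at $(2s_m,\dots,2s_m)$.

For $0\le j\le m$ and $a\in s_j\ZZ^n$, choose $b\in s_{j+1}\ZZ^n$ with $s_j\le|b-a|\lesssim s_j$. Let $w_j\xi$ be the coordinate along the axis from $a$ to $b$, and $w_j\varrho$ the distance to this axis. On the half-space $w_j\xi\le|b-a|$, define
\[
\Theta_{j,a}=H_j\big(e^{5(\xi+1)}q(\varrho)-1\big),\qquad q(\varrho)=e^{-\varrho^2}-e^{-1}.
\]
Here $H_0=k^{2\eta}$ and $H_{j+1}=e^{CL}H_j$, so that $\Theta_{j,a}\le H_{j+1}/2$. If $c_2$ is small, then $H_{m+1}\le k^{3\eta}$.

The function $\Theta_{j,a}$ is positive only in the tube $\{\xi>-1,\ \varrho<1\}$. It is at least $H_j$ where $\xi\ge-\frac12$ and $\varrho\le\frac12$. The part of the tube within $w_j$ of its end lies in $B(b,w_{j+1}/2)$. There it is dominated by $\Theta_{j+1,b}$ if $j<m$, and for $j=m$ this ball misses $D$. Hence
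\[
\Theta=\max\big(0,\max_{j,a}\Theta_{j,a}\big)
\]
is $k^C$-Lipschitz on $D$, and $0\le\Theta\le k^{3\eta}/2$. Where $\Theta>0$, it is touched from below by some $\Theta_{j,a}$ on the part of a ball of radius $w_j$ that lies in $D$.

On $[0,1]$ we have $25q+q''\ge2/e$ and $|q|+|q'|\gtrsim1$. The gradient $p$ of $\Theta_{j,a}$ lies in the plane of the axial and radial directions, and the trace of the Hessian on this plane is $H_jw_j^{-2}e^{5(\xi+1)}(25q+q'')$. So at the touching point $|p|\gtrsim k^{2\eta}/w_j\gg k$ and $\cM\Theta_{j,a}\gtrsim1/w_j$. On the ball, $|\nabla^i\Theta_{j,a}|\lesssim|p|w_j^{1-i}$ for $i=2,3$.

Let $K$ be the union of the cylinders $\{0\le\xi\le L,\ \varrho\le\frac12\}$ of level $0$. Then $\Theta\ge k^{2\eta}$ on $K\cap D$. Suppose that $f\in H^1(\RR^n)$ vanishes on $K$. Integration along rays in the cross-sections gives
\[
\int f^2\lesssim s_0^2L^{n-3}\log L\int|\nabla f|^2
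\]
on each coaxial cylinder of radius $s_0$. The Poincar\'e inequality extends this to $B(a,Cs_0)$, and we may sum over $a$. Since
\[
s_0^2L^{n-3}\log L=\delta^2L^{n-1}\log L\lesssim\lambda^{-1}(\log\log k)^{2-n},
\]
the first Dirichlet eigenvalue of $D\setminus K$ exceeds $2\lambda$.

\medskip\noindent\textbf{Step 2: The envelope.}
In each well replace $\tilde\psi$ by $\max(\tilde\psi,h+\Theta)$ on $D$. This changes it only in
\[
\cP'=\{x\in D:\tilde\psi<h+k^{3\eta}\}.
\]
As $S\ell\ge k^{4\eta}$, Lemma \ref{well}(b) shows that $\cP'$ is at distance $\gtrsim\ell$ from $\partial D$ and within $Ck^{-\eta}\ell$ of $Z$. Live children are at distance at least $\sigma\ell$ from $Z$, so they miss $\cP'$. We may therefore regard the replacement as part of digging the well. Call the final envelope $\psi$. It is $k^C$-Lipschitz.

By (c), all modifications made in a processed cell $Q$ and in its descendants stay at distance at least $\sigma^{11}\ell(Q)$ from $\partial Q$. Given $x$, let $Q$ be the smallest processed cell with $x\in Q$ and $\dist(x,\partial Q)\ge\sigma^{12}\ell(Q)$. Then $x$ is at distance at least $\frac12\sigma^{22}\ell(Q)$ from all modifications made in the children of $Q$. So on $B(x,\sigma^{23}\ell(Q))$, the envelope $\psi$ equals the function obtained immediately after processing $Q$. If there is no such cell, then $\psi=\psi_{\rm in}$ on $B(x,\sigma^{23})$.

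Suppose that $x$ lies neither in $\{\psi_{\rm in}=N\log|z|\}$ nor in one of the sets $\cP\cap\{\Theta=0\}$. Then $\psi$ is touched from below at $x$ by a function from Lemma \ref{corr}, Lemma \ref{well}, Step 1 or \eqref{initial}. Take $\rho=\sigma^{23}\ell(Q)$ in the first two cases, $\rho=\sigma^{23}w_j$ in the third, and $\rho=\sigma^{23}$ in the last. In each case the derivative bounds hold, and
\[
\rho\,\cM\psi_*(x)\ge\sigma^{25},\qquad|p|\gtrsim\sigma k,\qquad|p|\rho\gtrsim\sigma^{23}k^{2\eta}.
\]
So $\psi$ is admissible at $x$, provided that $\eta_1\le\eta/500$.

\medskip\noindent\textbf{Step 3: The exact part.}
In each well, solve $(-\Delta-\lambda)P_1=\lambda$ in $H_0^1(D\setminus K)$ and put $P=1+P_1$. By Step 1, we have $P\ge1$, $(\Delta+\lambda)P=0$ and $\|P\|_{L^2}\lesssim1$.

Choose a cutoff $\chi$ equal to $1$ on $\cP'\cap\{\psi\le h+k^\eta\}$ and supported in $\cP'\cap\{\psi\le h+2k^\eta\}$, with $|\nabla^j\chi|\lesssim_jk^{Cj}$. Its support is at distance at least $k^{-C}$ from $K\cup\partial D$. On it, interior estimates give $|\nabla^jP|\lesssim_jk^{C(j+1)}$. Let $\chi_0(\vartheta)$ pass from $1$ to $0$ on $[3\sigma,4\sigma]$, and set
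\[
v_0=\chi_0Y+\sum_{\text{wells}}e^h\chi P .
\]
The terms have disjoint supports. Wherever a cutoff varies, $e^\psi$ exceeds $|z|^N$ or $e^h$, respectively, by a factor of at least $\exp(k^\eta)$. On $\{\psi_{\rm in}=N\log|z|\}$ we have $|v_0|+|\nabla v_0|\ge e^\psi$ by \eqref{Y}. On $\cP\cap\{\Theta=0\}$ we have $v_0\ge e^h=e^\psi$.

Proposition \ref{realize} therefore applies. It yields a metric near $g$ and an eigenfunction $\varphi$ which is positive on all the sets $\cP\cap\{\Theta=0\}$.

\medskip\noindent\textbf{Step 4: The volume of the tube.}
The set $T_{\varphi,2\delta}$ is covered by the complement of the plateaus, the $C\delta$-neighbourhoods of their boundaries, and the $C\delta$-neighbourhoods of the thin tubes. The first two sets have volume $O((\log k)^{-n})$. In each well, the thickened tubes of one level occupy $\lesssim L^{1-n}|D|\lesssim L^{1-n}|\cP|$, and the plateaus are disjoint. Hence
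\[
|T_{\varphi,2\delta}|\lesssim(\log k)^{-n}+L^{1-n}\log\log k\lesssim\frac{(\log\log\lambda)^n}{(\log\lambda)^{n-1}} .
\]
This is the inequality of Theorem \ref{B}, with room to spare.

\medskip\noindent\textbf{Step 5: The eigenfunctions of Theorem \ref{C}.}
For (a), take $\sigma=k^{-\eta_1}$, $\ell_*=k^{-1-\eta_1}$, $\Theta=0$ and $K=\emptyset$. The balls $D$ are much smaller than the wavelength, so their Dirichlet eigenvalues exceed $2\lambda$. Steps 2 and 3 give an eigenfunction which is positive on every plateau. Thus $|\{\varphi\le0\}|\lesssim k^{-c\eta_1}$.

For (b), take $\sigma=k^{-\eta_1}$ and $\ell_*=1/k$, and omit the second phase. Put $\delta=k^{-1-c_1/2}$. This is much smaller than the sides of the cells in Proposition \ref{cover}(a). Suppose that a ball $B(x,\delta/2)$ inside such a cell contains no zero. By Harnack's inequality, the gradient estimate and Proposition \ref{realize}, the oscillation of $\psi$ on $B(x,\delta/4)$ is $O(\log k)$. This contradicts $|\nabla\psi|\delta\ge k^{c_1/2}$. Hence $|T_{\varphi,\delta/2}|=(1-o(1))|S^n|$.

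\medskip\noindent\textbf{Step 6: One metric.}
In each of the three constructions, $\lambda$ is simple and $0$ is a regular value of $\varphi$. So the eigenpair and the nodal set depend continuously on the metric, and the required inequality holds for all nearby metrics. For each $j$ and each of the three inequalities, the metrics having such an eigenfunction with $\lambda>j$ thus contain a dense open subset of $\cG$. By Baire's theorem the intersection of these sets is dense in $\cG$. \qed

\section{Appendix: from envelopes to eigenfunctions}
We prove Proposition \ref{realize}, following the scheme of \cite{O2,O3}. The beams go back to H\"ormander \cite[Chapter VI]{H}. A large integer $m$ is fixed before $N$. Implied constants may depend on $m$, but the exponents $C$ do not.

\medskip\noindent\textbf{Step 1: Beams.}
Let $x$ be an admissible point with $\vartheta(x)\ge3\sigma/2$. Let $\mathsf H=\nabla^2\psi_*(x)$, and let $t$ attain $\cM\psi_*(x)$. Put
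\[
\xi=(|p|^2+k^2)^{1/2}t,\qquad\zeta=p+i\xi,\qquad\tau=|\zeta|\rho,\qquad s=\frac{\mathsf H(p,p)+\mathsf H(\xi,\xi)}{|\zeta|^2}.
\]
Then $\zeta\cdot\zeta=-k^2$ and $s\gtrsim\mu_*^2|\zeta|/\rho$. Since $|p|$ is bounded by the Lipschitz constant of $\psi$, we also have $k^\eta\le\tau\le k^C$ and $\rho\ge k^{-C}$.

The form $E=\mathsf H-sI$ satisfies $E(p,p)+E(\xi,\xi)=0$. This is exactly the condition for a real symmetric $E'$ to exist with $E'\xi=Ep$ and $E'p=-E\xi$. We may take $|E'|\lesssim|E||\xi|/|p|\lesssim|\zeta|/\rho$. Thus $(E+iE')\zeta=0$.

Use normal coordinates $\rho y$ at $x$, and the rescaled metric in $y$. We seek polynomials $\Psi$ and $a=\sum_{j<m}\tau^{-j}a_j$ such that
\begin{gather*}
\tau\Psi=\rho\,\zeta\cdot y+\tfrac12\rho^2(E+iE')(y,y)+O(\tau|y|^3),\\
\langle d\Psi,d\Psi\rangle+(k\rho/\tau)^2=O(|y|^m),\\
2\langle d\Psi,da_j\rangle+a_j\Delta\Psi+\Delta a_{j-1}=O(|y|^m),\qquad a_{-1}=0 .
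\end{gather*}
The second equation already holds to first order. The rest is solved degree by degree, because $|\zeta|^{-1}\zeta\cdot\nabla$ has a uniformly bounded right inverse on homogeneous polynomials of each degree.

We take $a_j(0)=0$ for $j\ge1$, and make $n+1$ choices of $a_0$. In the first, $a_0(0)=1$. In the others, $a_0(0)=0$ and $\nabla a_0(0)=e_l+i\theta_l$. Here $\theta_l$ is real, $(e_l+i\theta_l)\cdot\zeta=0$ and $|\theta_l|\lesssim1/\mu_*$.

Let $b$ be $\re(e^{\psi(x)+\tau\Psi}a)$, cut off smoothly at $|y|\sim\tau^{-2/5}$. Since $\mu_*^2\ge\tau^{-1/10}$, on its support
\[
\psi(x)+\tau\re\Psi-\psi\le-c\tau\mu_*^2|y|^2+O(\tau|y|^3)\le-c'\tau\mu_*^2|y|^2 .
\]
Where the cutoff varies, this is at most $-c\tau^{1/10}$. Therefore
\[
|\nabla^jb|\lesssim_jk^{C(j+1)}\omega,\qquad|\nabla^j(\Delta+\lambda)b|\lesssim_jk^{C(j+1)-\eta m/3}\omega .
\]
As $\tau\ge k\rho$, the support has radius $O(k^{-2/5})$ and misses $\{\vartheta\le\sigma\}$.

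At $y=0$ the one-jets of the $n+1$ functions $b/\omega(x)$ are $(1,O(\tau))$ and $(0,e_l+o(1))$. So the matrix of these jets has an inverse of norm at most $k^C$ on a ball $B(x,k^{-C})$.

\medskip\noindent\textbf{Step 2: A random sum.}
Let $X=\{|v_0|+|\nabla v_0|<\omega\}$. Take all the beams $b_i$ belonging to a sufficiently fine $k^{-C}$-net in $X$. Put $v=v_0+k^{-C'}\sum\alpha_ib_i$, where the $\alpha_i$ are independent and uniform in $[-1,1]$. Choose $C'$ so large that $|v-v_0|+|\nabla(v-v_0)|\le\omega/2$.

At a fixed point of $X$, the probability that $|v|+|\nabla v|<2u\omega$ is at most $(uk^C)^{n+1}$. Since $|\nabla v|+|\nabla^2v|\le k^C\omega$, the bound $|v|+|\nabla v|\ge u\omega$ on $X$ follows if this event is avoided on a net of $(k^C/u)^n$ points. Take $u$ to be a small enough power of $k$. We obtain $v$ with $|v|+|\nabla v|\ge k^{-C}\omega$ everywhere, and $v>0$ on $\{v_0\ge\omega\}$.

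\medskip\noindent\textbf{Step 3: A potential.}
Put
\[
\theta=-\frac{(\Delta+\lambda)v}{2(v^2+|\nabla v|^2)},\qquad W=v(1+\theta v).
\]
Direct computation gives $(\Delta+\lambda+V)W=0$, where
\[
V=-\frac{4\langle\nabla\theta,\nabla v\rangle+v\Delta\theta+2\theta\Delta v+(\lambda-2)\theta v}{1+\theta v}.
\]
Given $r$ and $A$, for $m$ large both $V$ and $\theta v$ are $O(k^{-A})$ in $C^r$. We call such quantities negligible. On $\{\vartheta<\sigma\}$ we have $V=0$ and $W=Y$.

\medskip\noindent\textbf{Step 4: A metric.}
Consider the equation
\[
-\Delta f+\lambda(f^{(n+2)/(n-2)}-f)=Vf .
\]
Its linear part at $f=1$ is $-\Delta+4\lambda/(n-2)$, whose inverse has norm $O(1/\lambda)$ on $H^r$. The contraction principle in $H^r$, $r>n/2$, and elliptic regularity give a smooth solution with $f-1$ negligible. By the formula for a conformal change, $W/f$ is an eigenfunction of $f^{4/(n-2)}g$ with eigenvalue $\lambda$.

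To stay in $\cG$, cut off $f-1$. This gives $f_1$ equal to $1$ for $\vartheta\le\sigma/2$ and to $f$ for $\vartheta\ge3\sigma/4$. With $g_1=f_1^{4/(n-2)}g$ and $\varphi=W/f_1$, we have
\[
\Delta_{g_1}\varphi+\lambda(1+V_1)\varphi=0,
\]
where $V_1$ is negligible and supported in $\{\sigma/2\le\vartheta\le3\sigma/4\}$. By \eqref{Y}, $|\nabla\varphi|\gtrsim|z|^N$ on this set. So the unit covector $\nu=d\varphi/|d\varphi|_{g_1}$ has polynomially bounded derivatives there. Put
\[
g_2=(1+V_1)\,\nu^2+(1+V_1)^{1/(n-1)}(g_1-\nu^2).
\]
This multiplies the volume form by $1+V_1$ and divides the gradient of $\varphi$ by $1+V_1$. Hence $-\Delta_{g_2}\varphi=\lambda\varphi$. The differences $g_2-g$ and $\varphi/v-1$ are negligible, so $\varphi$ has the required sign and size.

\medskip\noindent\textbf{Step 5: Simplicity.}
Let $u$ be an eigenfunction of $g_2$ with eigenvalue $\lambda$, independent of $\varphi$. Take a small ball in $\{0<\vartheta<\sigma/2\}$, where $g_2=g_0$ and $\varphi=Y$.

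Suppose that $\nabla u$ is parallel to $\nabla\varphi$ throughout this ball. Then locally $u=G(\varphi)$, with
\[
G''(\varphi)|\nabla\varphi|^2=\lambda\big(\varphi G'(\varphi)-G(\varphi)\big).
\]
By \eqref{Y}, $|\nabla\varphi|$ is not a function of $\varphi$ on any open set. So $G''=0$, and $u$ is locally a multiple of $\varphi$. This contradicts unique continuation.

Since $n\ge3$, we can therefore choose a symmetric trace-free endomorphism field $\mathsf A$, supported in the ball, with $\mathsf A\nabla\varphi=0$ and $\int\langle\mathsf A\nabla u,\nabla u\rangle\ne0$. The metrics $g_2(e^{t\mathsf A}\cdot,\cdot)$ have the same volume form and the same gradient of $\varphi$, so $\varphi$ remains an eigenfunction. The first variation of the Dirichlet form on the eigenspace is nonzero. By analytic perturbation theory, the multiplicity of $\lambda$ drops for small $t\ne0$. Finitely many repetitions in disjoint balls make $\lambda$ simple. \qed

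\end{document}
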